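\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newcommand{\Z}{\mathbf Z}
\newcommand{\Q}{\mathbf Q}
\newcommand{\R}{\mathbf R}
\newcommand{\C}{\mathbf C}
\newcommand{\G}{\mathcal G}
\newcommand{\E}{\mathcal E}
\newcommand{\K}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cS}{\mathcal S}
\newcommand{\T}{\mathcal T}
\newcommand{\Ga}{\Gamma}
\newcommand{\La}{\Lambda}
\newcommand{\si}{\sigma}
\newcommand{\ep}{\varepsilon}
\newcommand{\sm}{\setminus}
\newcommand{\gen}[1]{\langle #1\rangle}
\newcommand{\st}{\operatorname{st}}
\newcommand{\lk}{\operatorname{lk}}
\newcommand{\pr}{\operatorname{pr}}
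\newcommand{\aut}{\operatorname{Aut}}

\begin{document}

\title{Action rigidity of right-angled Artin groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A group is \emph{action rigid} if it is commensurable with every group that shares a model geometry with it. We determine which right-angled Artin groups are action rigid. They are the ones that contain no $F_2\times F_2$ and that are abelian or have center of rank at most one. If the models are required to be locally finite graphs, then $F_2\times F_2$ is the only obstruction.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Background}
Let $\Ga$ be a finite simplicial graph, $G(\Ga)$ its right-angled Artin group (RAAG), and $X(\Ga)$ the universal cover of its Salvetti complex. We call $\Ga$ \emph{square-free} if it has no induced $4$-cycle. This is equivalent to $G(\Ga)$ containing no $F_2\times F_2$ \cite{Kam}. Two groups are \emph{commensurable} if they have isomorphic subgroups of finite index.

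Bestvina, Kleiner and Sageev \cite{BKS} asked whether a group $H$ quasi-isometric to an atomic RAAG $G$ has to be commensurable with $G$. A rigidity problem of this kind has two halves. The first is to make $G$ and $H$ act on one space, and the second is to deduce that they are commensurable. This paper settles the second half for every RAAG and every space.

\begin{definition}[\cite{SW,MSSW}]
A \emph{model geometry} for a group is a proper geodesic metric space on which it acts geometrically, that is, isometrically, properly and cocompactly. A group $G$ is \emph{action rigid} if every group that shares a model geometry with $G$ is commensurable with $G$.
\end{definition}

The closest earlier results are the following.

$\bullet$ Quasi-isometrically rigid groups are action rigid. This covers free products of free abelian groups \cite{BJN}. By work of Huang \cite{Hua18}, which builds on \cite{BKS,Hua17,HK}, it also covers $G(\Ga)$ when $\operatorname{Out}(G(\Ga))$ is finite and $\Ga$ is square-free and star-rigid. (Star-rigid means that no nontrivial symmetry fixes a vertex star pointwise.)

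$\bullet$ For the particular model $X(\Ga)$, Huang \cite{Hua18} proved that all uniform lattices are commensurable when $\Ga$ is square-free and star-rigid. He also found a lattice that is not residually finite whenever $\Ga$ has an induced square, extending \cite{Wis,BM}.

$\bullet$ Shepherd \cite{She}, extending Haglund \cite{Hag}, proved that a uniform lattice in $\aut X(\Ga)$ is commensurable with $G(\Ga)$ provided that its convex subgroups are separable.

$\bullet$ Leary and Minasyan \cite{LM} constructed irreducible lattices acting on the product of a plane and a tree. Hughes \cite{Hug1,Hug2} carried such examples over to products with $X(\Ga)$.

\subsection{Statement of results}

\begin{theorem}\label{main}
A right-angled Artin group is action rigid if and only if
\begin{enumerate}[(1)]
\item it contains no $F_2\times F_2$, and
\item it is abelian or its center has rank at most one.
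\end{enumerate}
\end{theorem}

The center of $G(\Ga)$ is generated by the \emph{cone vertices}, those adjacent to all other vertices. So both conditions can be read from $\Ga$. Most of the work goes into the combinatorial version of the theorem, in which the center plays no role.

\begin{theorem}\label{graphs}
The following are equivalent.
\begin{enumerate}[(1)]
\item $\Ga$ is square-free.
\item Whenever $G(\Ga)$ and a group $H$ act geometrically on the same connected locally finite graph, $H$ is commensurable with $G(\Ga)$.
\end{enumerate}
\end{theorem}

There is no hypothesis on the dimension of $G(\Ga)$, on its outer automorphism group, or on the symmetries of $\Ga$. The group $H$ is not assumed to be residually finite or torsion-free. One consequence is a form of Leighton's graph covering theorem \cite{Lei}.

\begin{corollary}\label{leighton}
Let $K_1$ and $K_2$ be finite connected simplicial complexes with isomorphic universal covers. If $\pi_1K_1$ is a RAAG containing no $F_2\times F_2$, then $K_1$ and $K_2$ have finite covers with isomorphic fundamental groups.
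\end{corollary}

Theorem \ref{main} applies to many RAAGs that are not quasi-isometrically rigid. For these it shows that rigidity fails in the first half of the problem.

\begin{corollary}\label{trees}
There are infinitely many pairwise quasi-isometric one-ended RAAGs no two of which share a model geometry.
\end{corollary}

Our conclusions concern abstract commensurability. We do not claim that the two actions are virtually conjugate. The proof also uses that the whole group $G(\Ga)$ acts, not just a subgroup of finite index.

\subsection{Discussion of the proofs}
Let $\Ga$ be square-free, and let $G=G(\Ga)$ and $H$ be uniform lattices in a totally disconnected group $\G$.

\emph{Step 1. An invariant flat space.} In the atomic case, quasi-isometries preserve the flat space of \cite{BKS}. In general transvections and partial conjugations destroy this invariance. We replace the flat space by a hyperbolic CAT(0) cube complex $Y$ on which $\G$ acts, and in which the stabilizers in $G$ are abelian. The input is Huang's theorem on stable flats \cite{Hua17}. We first cut $\Ga$ along cliques, as in \cite{GH,BGT}. We then cubulate each remaining piece using the components of complements of stars in the extension graph. These components are the branches studied in \cite{HuaII}.

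\emph{Step 2. Removing the flats.} Averaging over $G\backslash\G$ produces height functions. With their help we show that every uniform lattice in $\G$ is virtually $N\rtimes Q$. Here $N$ is a graph product of free abelian groups, and $Q$ acts geometrically on a convex subcomplex of $Y$. Agol's theorem \cite{Ago} applies to $Q$. The idea of collapsing the tori of a square-free RAAG to reach a hyperbolic group is due to Huang \cite{Hua18}; compare also \cite{GM}.

\emph{Step 3. Commensurating the groups $Q$.} Using separability, we fold each piece of $Y$ equivariantly onto a finite complex. This follows the strategy of Haglund and Shepherd \cite{Hag,She}, although $Y$ is not a building. The resulting common covers of the pieces are glued by a counting argument in the style of \cite{Lei,BK,Woo}.

\subsection{Organization of the paper}
Section \ref{prelim} collects background. Sections \ref{cliques} and \ref{flatspace} carry out Step 1, Sections \ref{rotations} and \ref{quotient} Step 2, and Sections \ref{types} and \ref{covers} Step 3. Section \ref{general} treats arbitrary model geometries and proves the corollaries. Section \ref{flex} shows that the hypotheses are necessary.

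\section{Preliminaries}\label{prelim}

Until Section \ref{flex}, $\Ga$ is square-free and $G=G(\Ga)$. Sets of vertices are identified with induced subgraphs, and cliques may be empty. We write $\lk$ and $\st$ for links and closed stars. A vertex is \emph{simplicial} if its link is a clique. Two vertices are \emph{twins} if they have the same star.

\subsection{The extension graph}
The Cayley graph of $G$ is the $1$-skeleton of $X(\Ga)$, and cosets of the subgroups $G(\La)$, $\La\subset\Ga$, are convex in it. Finitely many pairwise intersecting convex sets have a common point (the Helly property). The centralizer of $v\in\Ga$ is $G(\st v)$, and the normalizer of $G(\La)$ is $G(\La\cup\lk\La)$. Conjugates of the groups $G(\La)$ are called \emph{parabolic}. They are closed under taking roots, intersections of parabolic subgroups are parabolic, and chains of parabolic subgroups have bounded length. See \cite{AM}.

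The \emph{extension graph} $\widehat\Ga$ \cite{KK} has as vertices the conjugates of the generators. Two distinct ones are adjacent if they commute. For $g\in G$ and $\La\subset\Ga$ we write $g\La=\{gvg^{-1}:v\in\La\}$, which is an induced copy of $\La$. For a coset $U=gG(\La)$ we put
\[
G_U=gG(\La)g^{-1},\qquad \widehat U=\widehat\Ga\cap G_U=\bigcup_{h\in U}h\La .
\]
Every clique of $\widehat U$ lies in some $h\La$ with $h\in U$. For $v\in\La$, the copies $h\La$ and $hv\La$ share $h\st_\La(v)$.

\begin{lemma}\label{sqfree}
The graph $\widehat\Ga$ is square-free. If $u\in\widehat\Ga\sm g\Ga$, then $g\Ga\cap\st u$ is a clique.
\end{lemma}

\begin{proof}
Two elements of a RAAG either commute or generate $F_2$ \cite{Bau}. So an induced square in $\widehat\Ga$ would give $F_2\times F_2\le G$. For the second claim take $g=1$. If $u$ commutes with nonadjacent $w,w'\in\Ga$, then it lies in the abelian group $G(\lk w\cap\lk w')$. It is therefore one of the generators of that group.
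\end{proof}

\subsection{Lattices}
By a \emph{lattice} in a locally compact group $\G$ we mean a group $H$ with a homomorphism to $\G$ that has finite kernel and discrete cocompact image. We suppress the homomorphism from the notation. A $\G$-set is \emph{smooth} if its stabilizers are open. If $\omega$ is a point of a smooth $\G$-set, then $H_\omega$ is a lattice in $\G_\omega$, and $\G\omega$ is a finite union of $H$-orbits. So finiteness of the number of orbits can be checked on any one lattice.

Suppose that $G$ is a lattice in $\G$, and give $\G$ the word metric of a compact generating set. Then $G\to\G$ is a quasi-isometry, so $\G$ quasi-acts on $G$ with uniform constants. We write $A\approx B$ if $A$ and $B$ are at finite Hausdorff distance. If $A\approx B$ are open subgroups, then $A\cap B$ has finite index in both.

\subsection{Stable flats}
A clique $C\subset\Ga$ is \emph{stable} if every quasi-isometry from $G$ to a RAAG maps each coset of $G(C)$ to within Hausdorff distance $R$ of a coset of a standard subgroup, where $R$ depends only on $\Ga$ and the quasi-isometry constants.

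\begin{theorem}[{Huang \cite[\S3.2]{Hua17}}]\label{stable}
A clique $C$ is stable if and only if there are no vertices $v\in C$ and $w\notin C$ with $\lk v\subset\st w$.
\end{theorem}

Call $v\in\Ga$ \emph{loose} if $\lk v\subset\lk w$ for some $w\notin\st v$, and \emph{firm} otherwise. Loose vertices are simplicial and have no twins. If $v$ is firm and $\st v\subset\st w$, then $w$ is firm. We use the same words for the conjugates of $v$.

Let $\E$ be the graph of twin classes of firm vertices of $\widehat\Ga$. Thus $e\in\E$ is a finite set of commuting elements of $G$, and we write $r(e)$ for its size. Put
\[
K(e)=\{f\in\E:\ \st e\subset\st f\text{ in }\widehat\Ga\}.
\]
A clique $\si\subset\E$ is \emph{closed} if it contains $K(e)$ for each $e\in\si$. It generates a free abelian parabolic subgroup $\gen\si$. By Theorem \ref{stable}, the closed cliques are exactly the conjugates of the stable cliques.

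The stabilizer $G_e$ is a conjugate of some $G(\st v)$. Let $\pr_e:G_e\to\gen e\cong\Z^{r(e)}$ be the retraction that kills the other generators.

\begin{lemma}\label{action}
If $G$ is a lattice in $\G$, then $\G$ acts smoothly on the graph $\E$, preserving $K$ and $r$. Moreover $g\gen\si\approx\gen{g\si}$ for all $g\in\G$ and all closed cliques $\si$.
\end{lemma}

\begin{proof}
Since quasi-isometries can be composed, the image of a stable flat is close to a stable flat. So $\G$ acts on the poset of closed cliques, preserving ranks. The cliques $K(e)$ are the elements that have a unique maximal element below them, namely $K(e)\sm\{e\}$. Two of them have a common upper bound exactly when the corresponding vertices are equal or adjacent. This gives the action.

The bound $R$ is uniform over $\G$. Hence the stabilizers are closed, and a compact subset of $\G$ moves a given vertex to only finitely many others. So the stabilizers are open.
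\end{proof}

\begin{lemma}\label{center}
Let $\La$ be square-free with set of cone vertices $K$, and let $G(\La)$ be a lattice in $\cL$. Then $\cL$ has a commensurated open subgroup $\K$ in which $G(K)$ is a lattice. If $\cL$ is totally disconnected, we may take $\K=M\rtimes G(K)$ with $M$ compact and open.
\end{lemma}

\begin{proof}
Put $L=\La\sm K$. If $L$ is empty, take $\K=\cL$. Otherwise $L$ is not a join, because $\La$ is square-free and $L$ contains no cone vertex.

Suppose that $L$ contains a vertex $w$ that is firm in $\La$. The conjugates of $G(\st w)$ intersect in a proper normal parabolic subgroup containing $G(K)$, which must be $G(K)$. Finitely many conjugates already have this intersection. Let $\K$ be the intersection of the corresponding stabilizers from Lemma \ref{action}.

If there is no such $w$, then $L$ has no edges and $G(L)$ is a nonabelian free group. The quasi-action of $\cL$ descends to $G(L)$, so $\cL$ acts on its space of ends. Let $\K$ be the stabilizer of a partition of this space into three nonempty clopen sets. It is open by the argument of Lemma \ref{action}. It meets $G(\La)$ in $G(K)$, because nontrivial elements of $G(L)$ have north-south dynamics.

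In all cases $gG(K)\approx G(K)$ for $g\in\cL$, so $\K$ is commensurated. Finally, a compactly generated totally disconnected group of polynomial growth has a compact open normal subgroup $M$ \cite{Tro}. Apply this to $\K$, and replace $\K$ by its finite index subgroup $MG(K)$.
\end{proof}

\emph{In Sections \ref{cliques}--\ref{covers}, $G$ is a lattice in a totally disconnected locally compact group $\G$.}

\section{Splitting along cliques}\label{cliques}

An \emph{atom} is a graph that is not a clique and is not separated by any clique. Call $\La\subset\Ga$ \emph{good} if it satisfies the following two conditions, in which stars and links are taken in $\Ga$.
\begin{enumerate}[(a)]
\item If $v\in\La$ is firm and $\st v\subset\st w$, then $w\in\La$.
\item If $x\in\La$ is loose, then $\La$ contains $\st x$ and a vertex $x'\notin\st x$ with $\lk x\subset\lk x'$.
\end{enumerate}
For a coset $U$ of $G(\La)$ with $\La$ good, let $\E(U)=\{e\in\E:e\subset\widehat U\}$.

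\begin{proposition}\label{tree}
The group $\G$ acts smoothly and cocompactly on a tree $\T$, without inversions, so that the following hold.
\begin{enumerate}[(1)]
\item Every $e\in\E$ fixes a vertex.
\item The stabilizer in $G$ of an edge is $\gen\si$ for a closed clique $\si$.
\item The stabilizer in $G$ of a vertex is either of that form, or is $G_U$ for a coset $U$ of $G(\La)$ with $\La$ a good atom.
\end{enumerate}
\end{proposition}

\begin{proof}
We prove more generally that if $U$ is a coset of $G(\La)$ with $\La$ good, and $\cL\le\G$ is open with $\cL\cap G=G_U$, then the proposition holds for $\cL$, $G_U$ and $\E(U)$. The group $\cL$ preserves $\E(U)$, because $e\in\E(U)$ exactly when $\gen{K(e)}$ lies in a neighborhood of $G_U$.

We use induction on $|\La|$. If no clique separates $\La$, take $\T$ to be a point; a good clique is stable by (a) and (b). Otherwise let $k\ge0$ be the least size of a separating clique.

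\smallskip
\emph{Step 1. Blocks.} Let $C$ be a separating $k$-clique. By minimality, each vertex of $C$ has a neighbor in every component of $\La\sm C$. So the vertices of $C$ are not simplicial, and $C$ is stable by (a).

Cut $\La$ along separating $k$-cliques for as long as possible. A clique that separates one of the pieces also separates $\La$. The result is a tree of subgraphs, the \emph{blocks}, whose edges are labeled by separating $k$-cliques of $\La$. Each block has more than $k$ vertices and has no separating clique of size at most $k$. Each clique of $\La$ lies in a block. The neighbors in a block $\beta$ of a vertex outside $\beta$ lie in a single edge label.

Let $\cS$ be the Bass--Serre tree of the corresponding splitting of $G_U$. Its vertices are the cosets $V\subset U$ of the groups $G(\beta)$. Each edge stabilizer is generated by a closed clique $c$, which we call a \emph{cut}. The edges with a given cut form a subtree, its \emph{cylinder}. Call $V$ and its block \emph{visible} if $V$ lies in at least two cylinders. If a block $\beta$ with an edge label $C$ is not visible, then $G(\beta)$ normalizes $G(C)$. So $\beta$ is the join of $C$ with the connected graph $\beta\sm C$. We call such a block \emph{free} if $\beta\sm C$ is a single loose vertex.

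Every block $\beta$ that is not free is good. If (a) failed for $v\in\beta$ and $w\notin\beta$, then $\st_\beta v$ would lie in an edge label, and the clique $\lk_\beta v$ would separate $\beta$. For (b), a loose vertex $x\in\beta$ lies in no edge label, so $\st x\subset\beta$. The clique $\lk x$ separates $x$ from $x'$, so $|\lk x|\ge k$. If $|\lk x|=k$, then $\beta=\st x$ is free. Otherwise a block containing $\lk x\cup\{x'\}$ meets $\beta$ in more than $k$ vertices, and so equals $\beta$.

\smallskip
\emph{Step 2. The tree of cylinders is $\cL$-invariant.} Let $c$ be any $k$-clique of $\widehat U$, and let $V$ be a coset of $G(\beta)$. For $h\in V$ the graph $h\beta\sm c$ is connected and nonempty. No star in $h\beta$ lies in $c$, since otherwise a link of size less than $k$ would separate $\beta$. So these graphs overlap for adjacent $h$, and $\widehat V\sm c$ is connected. Commuting elliptic elements have a common fixed vertex. It follows that
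\begin{equation}\label{components}
\parbox{0.85\textwidth}{the components of $\widehat U\sm c$ correspond bijectively to the components of $\cS$ minus the open edges with stabilizer $\gen c$.}
\end{equation}

Let $F\subset U$ be a standard flat with stabilizer $\gen c$. If $c$ is a cut, then $F$ separates $U$, and at least two components contain points arbitrarily far from $F$.

If $c$ is not a cut, we claim that $U\sm N_R(F)$ is connected for all $R$. Given $x\in U$, choose $u\in x\La\sm c$. The hyperplanes crossing the line $\gen ux$ miss $F$, so one of its two rays from $x$ moves monotonically away from $F$. If $u,u'\notin c$ are adjacent, the distance to $F$ is a proper function on each plane $\gen{u,u'}x$. So the ends of all standard lines in the directions $u$ and $u'$ are connected to each other outside $N_R(F)$. By \eqref{components}, the graph $\widehat U\sm c$ is connected, and it has more than one vertex. The claim follows.

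Thus $\cL$ permutes the cuts. By \eqref{components}, the cylinder of $c$ lies between those of $c'$ and $c''$ exactly when $c$ separates $c'\sm c$ from $c''\sm c$ in $\widehat U$. This can be tested in $\E(U)$, because shortest paths have no simplicial interior vertices. The visible vertices correspond to the maximal sets of at least two cuts no two of which have a third cut between them. Hence $\cL$ acts smoothly on the bipartite tree of cuts and visible vertices, which is the tree of cylinders of \cite{GL}.

\smallskip
\emph{Step 3. Splitting the stabilizer of a cut.} Fix a cut $c$. After conjugating, its stabilizer in $G_U$ is $G(C)\times G(L)$ with $L=\lk_\La C$. The group $G(L)$ is the free product of the groups $G(L\cap\beta)$ over the blocks $\beta\supset C$. We call the conjugates of those with $\beta$ not free the \emph{factors}. Let $\cS'$ be a cocompact $G(L)$-tree with trivial edge stabilizers whose nontrivial vertex stabilizers are the nontrivial factors.

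By Lemma \ref{center}, $G(C)$ normalizes a compact open subgroup $M\le\cL_c$. The subgroup $\K=MG(C)$ is commensurated by $\cL_c$. Let $\Omega$ consist of the visible vertices in the cylinder of $c$, together with the $e\in\E(U)\sm c$ that are adjacent to all of $c$. Choose a connected $\cL_c$-graph $\Xi$ with vertex set $\cL_c/\K\sqcup\Omega$ and finitely many orbits of edges, each edge having an endpoint in $\cL_c/\K$. Since $G(C)$ fixes $\Omega$ pointwise, the edge stabilizers of $\Xi$ are commensurable with $\K$.

Let $G(C)$ act trivially on $\cS'$. The stabilizer in $G(C)\times G(L)$ of each vertex of $\Xi$ is elliptic in $\cS'$, so there is an equivariant map $\Xi\to\cS'$. Each edge of $\cS'$ pulls back to a partition of the vertices of $\Xi$ that is crossed by at most $m$ edges, for some fixed $m$.

By \cite[II.2.20]{DD}, there is an $\cL_c$-invariant nested family of partitions, each crossed by finitely many edges, such that every partition crossed by at most $m$ edges is a finite Boolean combination of its members. Let $\T_c$ be the associated structure tree, subdivided to remove inversions. Its edge stabilizers are open and commensurable with $\K$, so they meet $G(L)$ trivially. The vertex stabilizers of $\Xi$ are elliptic in $\T_c$.

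Every factor is elliptic in $\T_c$, since it either fixes a point of $\Omega$ or is one-ended. Conversely, suppose that $1\ne g\in G(L)$ is elliptic in $\T_c$, and let $\xi$ be a vertex of $\Xi$. For each edge of $\T_c$, all but finitely many terms of the sequence $(g^j\xi)_{j\in\Z}$ lie on the same side. The same then holds for each edge of $\cS'$, so $g$ is elliptic in $\cS'$. Therefore the nontrivial stabilizers in $G(L)$ of vertices of $\T_c$ are exactly the nontrivial factors.

If $G(L)$ is elliptic, replace $\T_c$ by a point. Otherwise replace it by the minimal $G(L)$-subtree. This subtree is fixed pointwise by the elliptic central subgroup $G(C)$. It is $\cL_c$-invariant, because $\cL_c$ and its lattice have the same limit set.

\smallskip
\emph{Step 4. Assembly.} In the tree of cylinders, replace each $c$ by $\T_c$. Attach each edge $(c,V)$ equivariantly to a vertex $t_V$ fixed by $\cL_c\cap\cL_V$. If the factor belonging to $V$ is nontrivial, then it is the stabilizer of $t_V$ in $G(L)$. In that case $t_V$ determines $V$, so $\cL_{t_V}\le\cL_V$. Collapse all edges of this kind.

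In the resulting tree, the stabilizers in $G$ of edges are generated by cuts. The stabilizers of vertices are generated by cuts, or are the groups $G_V$ for blocks that are not free. In particular every $e\in\E(U)$ is elliptic. Apply the induction hypothesis at the vertices of the second kind. Cuts are elliptic in the trees that it provides. So the stabilizers in $\cL$ of the adjacent edges have bounded orbits there, and fix vertices. We may therefore substitute these trees for the vertices.
\end{proof}

\section{An invariant flat space}\label{flatspace}

\subsection{Branches}
Fix a coset $U$ of $G(\La)$, where $\La$ is a good atom. An atom has no simplicial vertices, so $\E(U)$ is $\widehat U$ with twins identified. We regard each $g\La$, $g\in U$, as a subgraph of $\E(U)$.

A \emph{branch at} $e\in\E(U)$ is a component $B$ of $\E(U)\sm\st e$. Its set of neighbors is denoted by $\partial B$. Put
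\[
P_e=\{g\in U:e\in g\La\},\qquad X(B)=\{g\in U:g\La\cap B\ne\emptyset\}.
\]

\begin{lemma}\label{branches}
Let $B$ be a branch at $e$.
\begin{enumerate}[(1)]
\item $\partial B$ is not a clique.
\item $X(B)$ is convex. The set $X(B)\cap P_e$ is nonempty and contains no edge in a direction belonging to $e$.
\item The sets $X(B)\sm P_e$ partition $U\sm P_e$, and no edge joins two of them.
\item The stabilizer of $B$ in $G_U\cap G_e$ lies in $\ker\pr_e$.
\end{enumerate}
\end{lemma}

\begin{proof}
Assume that $U=G(\La)$ and that $e$ contains $v\in\La$, and take stars in $\La$. Then $P_e=G(\st v)$. If $\Theta$ is a component of $\La\sm\st v$, its set of neighbors $\partial\Theta$ separates it from $v$. So $\partial\Theta$ is not a clique. It contains no element of $e$.

The group $G(\La)$ is a star of groups with center $G(\st v)$, leaves $G(\Theta\cup\partial\Theta)$, and edge groups $G(\partial\Theta)$. The edges at the central vertex of the Bass--Serre tree are the pairs $(\Theta,S)$, where $S\subset P_e$ is a coset of $G(\partial\Theta)$. Fix one, and let $X$ be the union of the vertex cosets beyond it. Then $X$ is convex and $X\cap P_e=S$.

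The elements of $\widehat U$ that do not commute with $v$ do not fix the central vertex. Let $B$ consist of those whose fixed subtree lies beyond $(\Theta,S)$. Commuting elliptic elements have a common fixed vertex, so $B$ is a union of branches. Each element of $g\La$ fixes a vertex coset containing $g$. Hence $g\La\cap B$ is empty for $g\notin X$, equals $g\Theta$ for $g\in S$, and equals $g\La\sm\st e$ for $g\in X\sm S$. In the last two cases it is connected and nonempty, by Lemma \ref{sqfree} and the definition of an atom.

If $g$ and $gw$ both lie in $X$, then $g\st w$ meets $B$. When both lie in $S$, this holds because $w\in\partial\Theta$. Otherwise it follows from Lemma \ref{sqfree}, since $\st w$ is not a clique. So $B$ is a single branch and $X=X(B)$. All four statements follow.
\end{proof}

\subsection{The cube complex of an atom}
Let $\mathcal M$ be the set of maximal cliques of $\E(U)$, and let $[B]$ be the set of those that meet the branch $B$. A maximal clique either contains $e$, or lies in $[B]$ for exactly one branch $B$ at $e$. We call the partition $\{[B],\mathcal M\sm[B]\}$ a \emph{wall with apex $e$}.

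Let $e,f$ be distinct and nonadjacent, and let $B_e^f$ be the branch at $e$ that contains $f$. Then
\begin{equation}\label{nest}
\text{every branch $B\ne B_e^f$ at $e$ is contained in $B_f^e$.}
\end{equation}
Indeed, $B$ misses $\st f$. Since $\st e\cap\st f$ is a clique and $\partial B$ is not, some vertex of $\partial B\sm\st f$ joins $B$ to $e$.

By \eqref{nest}, $[B_e^f]\cup[B_f^e]=\mathcal M$. These two sets also intersect: take a maximal clique containing a vertex of $\partial B_e^f\sm\st f$ and one of its neighbors in $B_e^f$. Together with \eqref{nest}, this shows that walls with nonadjacent apexes are distinct and do not cross. If $e$ and $f$ are equal or adjacent, then a maximal clique containing both lies in no branch at $e$ or $f$. We draw three conclusions.

$\bullet$ The apexes of a wall form a clique.

$\bullet$ Each wall has a well-defined \emph{positive side} $[B]$. This side determines $X(B)$, as the set of $g$ such that $g\La$ contains a member of $[B]$.

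$\bullet$ Apexes of crossing walls are distinct and adjacent.

Let $\mu\subset g\La$ and $\mu'\subset g'\La$ be maximal cliques. By Lemma \ref{branches}(3), a wall with apex $e$ can separate them only if $P_e$ meets a fixed path from $g$ to $g'$. So finitely many walls separate them.

Let $Y_U$ be the dual CAT(0) cube complex \cite{Sag}. A vertex is a choice of pairwise intersecting sides of the walls that differs on only finitely many walls from the choice given by some $\mu$. We write $y\in B$ if $y$ chooses $[B]$, and we orient each edge toward the positive side of its wall. Put
\[
\si(y)=\{e\in\E(U):\ y\text{ lies in no branch at }e\}.
\]
This is a clique, since $[B_e^f]\cup[B_f^e]=\mathcal M$. It is closed, since for $f\in K(e)$ each branch at $f$ lies in a branch at $e$. Along an edge $y\to y'$, the set $\si(y')$ is obtained from $\si(y)$ by deleting the apexes of the wall.

\begin{lemma}\label{atom}
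The complex $Y_U$ is hyperbolic. The group $G_U$ acts cocompactly on it, with $G_y=\gen{\si(y)}$. There is an equivariant assignment of a $\gen{\si(y)}$-orbit $X(y)\subset U$ to each vertex $y$, such that
\begin{enumerate}[(1)]
\item each $g\in U$ lies in finitely many $X(y)$;
\item if $y\in B$, then $X(y)\subset X(B)$;
\item if the edge $y\to y'$ enters $B$, then $X(y')=X(y)\cap X(B)$.
\end{enumerate}
\end{lemma}

\begin{proof}
A geodesic crosses at most two walls with a given apex. So each side of a large isometrically embedded square grid would cross two walls with nonadjacent apexes. This would give an induced square in $\E(U)$. Hence such grids have bounded size, which implies hyperbolicity \cite{CDEHV}.

Let $Y_e=\{y:e\in\si(y)\}$ and $u\in e$. We claim that $u$ fixes $Y_e$ pointwise. Let $B$ be a branch at some $f$. If $e\in\partial B$, then $u$ fixes $f$ and a vertex of $B$, so $uB=B$. If $e\notin B\cup\partial B$, then $B$ lies in a branch at $e$. If $e\in B$, then the complement of $[B]$ lies in $[B_e^f]$. In the last two cases the wall does not cross $Y_e$. So $u$ preserves both sides of each wall that crosses $Y_e$, and the claim follows.

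Put $X_e(y)=P_e$ if $e\in\si(y)$, and $X_e(y)=X(B)$ if $y$ lies in the branch $B$ at $e$. These convex sets intersect pairwise, for the following reasons. Two sets $P_e$ meet because $\si(y)$ is a clique. Two sets $X(B)$ meet because the corresponding sets $[B]$ do. If $X(B)$ missed $P_e$, then by Lemma \ref{branches}(3) we would have $[B]\subset[B']$ for a branch $B'$ at $e$, contrary to $e\in\si(y)$.

Any given $g\in U$ lies in all but finitely many $X_e(y)$, as one sees by comparing $y$ with a maximal clique in $g\La$. By the Helly property, the nearest point to $g$ in the intersection of the exceptional sets lies in all of the $X_e(y)$. So $X(y)=\bigcap_eX_e(y)$ is nonempty and convex. By Lemma \ref{branches}(2), all its edges have directions in $\si(y)$. It is also invariant under $G_y\supset\gen{\si(y)}$. Hence it is a single $\gen{\si(y)}$-orbit, and $G_y=\gen{\si(y)}$.

Statement (2) holds by definition. If $g\in X(y)$, then $g$ determines the branch of $y$ at each $e\notin g\La$, and leaves finitely many possibilities at each $e\in g\La$. This gives (1). In (3), the sets $X_e(y)$ and $X_e(y')$ together still intersect pairwise. So $X(y')$ meets $X(y)$, and is therefore contained in it. The inclusion $X(y)\cap X(B)\subset X(y')$ holds by definition. Cocompactness follows from (1) and (3).
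\end{proof}

\subsection{The complex $Y$}
The complex $Y_U$ depends only on the graph $\E(U)$. So if $G_U$ is the stabilizer in $G$ of a vertex of $\T$, then the stabilizer of that vertex in $\G$ acts smoothly on $Y_U$, preserving orientations. The stabilizer of an adjacent edge of $\T$ contains some $\gen\si$ cocompactly, and $\gen\si$ fixes the vertex given by any maximal clique containing $\si$. So this edge stabilizer preserves a cube, and fixes its initial vertex.

Replace each such vertex of $\T$ by $Y_U$, and attach the edges equivariantly. This gives a CAT(0) cube complex $Y$. We call the edges coming from $\T$ \emph{bridges}. The subcomplexes corresponding to vertices of $\T$ are the \emph{parts} of $Y$. Each part is a point or a complex $Y_U$.

Let $Y_e$ now denote the fixed set of $e$ in $Y$. An \emph{exit} of $e$ is a half-space that misses $Y_e$ and contains a vertex adjacent to $Y_e$. We summarize what has been proved.

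\begin{proposition}\label{Y}
The complex $Y$ is hyperbolic, and $\G$ acts on it smoothly and cocompactly. Moreover:
\begin{enumerate}[(1)]
\item The stabilizer in $G$ of a cube $c$ fixes it pointwise, and equals $\gen{\si(c)}$ for a closed clique $\si(c)$. We have $\si(gc)=g\si(c)$ for $g\in\G$.
\item $Y_e$ is a nonempty convex subcomplex. It meets $Y_f$ exactly when $e$ and $f$ are equal or adjacent.
\item The exits of $e$ partition the vertices outside $Y_e$. Their stabilizers in $G_e$ lie in $\ker\pr_e$.
\end{enumerate}
\end{proposition}

\begin{proof}
The equivariance in (1) follows from Lemma \ref{action}, because $\gen{\si(c)}\approx\G_c$. Statement (2) follows from (1) and Proposition \ref{tree}(1). An exit is bounded either by a bridge $\ep$ with $e\notin\si(\ep)$, or by the wall of a branch at $e$. Two such walls never cross, and Lemma \ref{branches}(4) completes the proof of (3).
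\end{proof}

\section{Rotation subgroups}\label{rotations}

For $e\in\E$, Lemma \ref{center} gives a commensurated open subgroup $\K_e=M\rtimes\gen{K(e)}$ of $\G_e$. Conjugation induces a representation $\rho$ of $\G_e$ on $(\K_e/M)\otimes\Q$. It depends only on the commensurability class of $\K_e$. Its kernel $\G_e^0$ contains both $\K_e$ and $G_e$, so it is open and of finite index.

\begin{lemma}\label{heights}
There are continuous epimorphisms $\phi_e:\G_e^0\to E_e\cong\Z^{r(e)}$, whose kernels depend $\G$-equivariantly on $e$, with the following properties.
\begin{enumerate}[(1)]
\item $\phi_e$ vanishes on the stabilizer of each exit of $e$.
\item If $\si$ is a closed clique of neighbors of $e$, and the powers of $g\in\G_e^0$ stay at bounded distance from $\gen\si$, then $\phi_e(g)=0$.
\item For each closed clique $\si$, the map $(\phi_e)_{e\in\si}$ embeds a finite index subgroup of $\gen\si$ with finite index in $\bigoplus_{e\in\si}E_e$.
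\end{enumerate}
\end{lemma}

\begin{proof}
We define $\phi_e$ for one $e$ in each $\G$-orbit, and transport it by conjugation. The representation $\rho$ preserves the span of $K(e)\sm\{e\}$, so it descends to the quotient $\gen e\otimes\Q$. Choose a compact open fundamental domain $\mathcal F$ for $G_e$ in $\G_e$, and define $\beta:\G_e\to G_e$ by $x\in\beta(x)\mathcal F$. Using the invariant probability measure, put
\begin{equation}\label{transfer}
\phi_e(g)=\int_{G_e\backslash\G_e}\rho(x)^{-1}\bigl(\pr_e\beta(xg)-\pr_e\beta(x)\bigr)\,dx .
\end{equation}
The integrand is locally constant, so the value is rational. We have $\phi_e(gh)=\phi_e(g)+\rho(g)\phi_e(h)$. So the restriction to $\G_e^0$ is a continuous homomorphism whose kernel is normal in $\G_e$. Its image $E_e$ is finitely generated, because $\G_e^0$ is compactly generated.

For $g\in\G_e^0$ we have $\phi_e(g)=\lim\phi_e(g^j)/j$, and by dominated convergence we may take the limit inside the integral. If $g$ stabilizes an exit $B$, then $xg^j$ stays near the stabilizer of $xB$ in $G_e$. In the situation of (2), $xg^j$ stays near $\gen{x\si}$. Since $\pr_e$ vanishes on these groups, (1) and (2) follow.

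If $g\in\gen{K(e)}$, then the integrand for $g^j$, divided by $j$, tends to $\pr_e(g)$. So $\phi_e(\K_e)$ has full rank, and this property survives transport by conjugation. By (2), $\phi_e$ kills a power of each element of a neighbor $f$ unless $e\in K(f)$. So the map in (3) is block triangular, with diagonal blocks of full rank.
\end{proof}

\begin{lemma}\label{rot}
Let $H$ be a lattice in $\G$. For all sufficiently divisible $n$ there are subgroups $A_e\le H\cap\G_e^0$, with $hA_eh^{-1}=A_{he}$ for $h\in H$, such that:
\begin{enumerate}[(1)]
\item $\phi_e$ maps $A_e$ isomorphically onto $nE_e$, and $A_e$ is central in $H\cap\G_e^0$.
\item If $f$ is adjacent to $e$, then $A_e\le\ker\phi_f$.
\item $A_e$ fixes $Y_e$ pointwise.
\item For each vertex $y$, the groups $A_e$ with $e\in\si(y)$ generate their direct sum $A_y$, and $A_y$ has finite index in $H_y$.
\end{enumerate}
\end{lemma}

\begin{proof}
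Choose a free abelian subgroup $Z_e$ of finite index in $H\cap\K_e$. The group $H\cap\G_e^0$ is finitely generated, and each of its elements centralizes a finite index subgroup of $Z_e$. So after shrinking $Z_e$ we may assume that it is central in $H\cap\G_e^0$, normal in $H_e$, and equivariant in $e$.

The group $\gen{K(e)}$ fixes $Y_e$ and all neighbors of $e$. Hence $\K_e$, and with it $Z_e$, has finite orbits on both sets. The group $H_e$ has finitely many orbits on both. Replacing $Z_e$ by a group of powers, we may therefore assume that it fixes $Y_e$ pointwise and lies in $\G_f^0$ for every neighbor $f$. Put
\[
A_e=\{z\in Z_e:\ \phi_e(z)\in nE_e,\ \ \phi_f(z)=0\text{ for }f\in K(e)\sm\{e\}\}.
\]
Lemma \ref{heights}(3) gives (1) for sufficiently divisible $n$. Lemma \ref{heights}(2) gives (2) for the neighbors $f\notin K(e)$. By (1) and (2), adjacent groups commute and $A_y$ is a direct sum. By Lemma \ref{heights}(3), the map $(\phi_e)_{e\in\si(y)}$ has compact kernel on a finite index subgroup of $\G_y$. This gives the rest of (4).
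\end{proof}

The next lemma compares the subgroups $A_y$ of different lattices.

\begin{lemma}\label{count}
Let $S$ be an $A_y$-invariant set of edges at $y$. The number of $A_y$-orbits in $S$ depends only on $n$ and on the $\G$-orbit of the pair $(y,S)$. In particular it does not depend on $H$.
\end{lemma}

\begin{proof}
Let $\mathcal J$ be the group of $g\in\G_y$ that preserve $S$ and satisfy $g\in\G_e^0$ and $\phi_e(g)\in nE_e$ for all $e\in\si(y)$. Then $\mathcal J=M\rtimes A_y$, where $M$ is the common kernel of these $\phi_e$.

Let $\ep\in S$. If $e\in\si(\ep)$, then $A_e$ fixes every edge in $\mathcal J\ep$. If $e\in\si(y)\sm\si(\ep)$, then $\phi_e$ vanishes on $\mathcal J_\ep$, by Lemma \ref{heights}(1). So each $A_y$-orbit in $\mathcal J\ep$ meets $M\ep$ exactly once, and the number of these orbits is $|M\ep|$. The groups $\mathcal J$ and $M$ were defined without reference to $H$.
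\end{proof}

\section{The hyperbolic quotient}\label{quotient}

Fix a lattice $H$ and an integer $n$ as in Lemma \ref{rot}. Let $N\lhd H$ be generated by all the $A_e$, and put
\[
H_e^*=\{h\in H\cap\G_e^0:\ \phi_e(h)\in nE_e\}.
\]
For each $e$ choose a set $\mathbb L_e$ of \emph{levels} on which $nE_e$ acts simply transitively, and let $H_e^*$ act on it through $\phi_e$. By Lemma \ref{heights}(1), we can choose an $H_e^*$-equivariant map from the set of exits of $e$ to $\mathbb L_e$. Each vertex $y\notin Y_e$ then has a level $\ell_e(y)$. The group $A_e$ permutes the levels at $e$ simply transitively, and preserves the levels at the neighbors of $e$.

Say that $\ell\in\prod_e\mathbb L_e$ is \emph{realized at $y$} if $\ell_e=\ell_e(y)$ for all $e\notin\si(y)$. Fix an $\ell$ that is realized somewhere, and let $D$ be the subcomplex spanned by the vertices at which it is realized. It is an intersection of half-spaces, so it is convex. Let $\E_D\subset\E$ be the subgraph of those $e$ for which $Y_e$ meets $D$.

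\begin{lemma}\label{domain}
The group $N$ is the graph product of the groups $A_e$ over $\E_D$. Each $N$-orbit of cubes contains exactly one cube of $D$, and $N_y=A_y$ for every vertex $y$.
\end{lemma}

\begin{proof}
Let $\widetilde N$ be the graph product. It acts on $Y$ through $N$. Consider a cube at a vertex $y\in D$. For each $e\in\si(y)$, at most one of its edges at $y$ leaves $Y_e$. Adjusting these levels one at a time, we move the cube into $D$ by an element of $A_y$. Since $Y$ is connected, $Y=\widetilde ND$. It follows that every $e\in\E$ has an $\widetilde N$-translate in $\E_D$, so $\widetilde N\to N$ is onto.

Let $e,f\in\E_D$ be distinct and nonadjacent. Then $Y_f$ lies in a single exit of $e$, which has level $\ell_e$, and the same holds with $e$ and $f$ exchanged. An exit of $f$ whose level is not $\ell_f$ is therefore disjoint from $Y_e$, and it is adjacent to $Y_f$. So all its vertices have level $\ell_e$ at $e$.

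Now let $y\in D$, and let $1\neq g\in\widetilde N$ have least syllable length in $gA_y$. Suppose that a reduced word for $g$ begins with $a\in A_e$. We show by induction on length that $gy\notin Y_e$ and $\ell_e(gy)=a\ell_e$.

Write $g=ag_1g_2$, where the syllables of $g_1$ belong to neighbors of $e$, and $g_2$ is trivial or begins with a syllable in some $A_f$ with $f\notin\st e$. If $g_2=1$, then $e\notin\si(y)$ by minimality, so $y$ has level $\ell_e$. Otherwise $g_2y$ has level $\ell_e$ at $e$, by induction and the previous paragraph. The element $g_1$ preserves this level, and the assertion follows.

Thus $gy\in D$ implies $g\in A_y$. As $A_y$ embeds in $H$, the lemma follows.
\end{proof}

So $H/N$ acts on $Y/N\cong D$, cocompactly and with finite stabilizers. The complex $D$ is convex in $Y$, and hence hyperbolic. We use the following theorem.

\begin{theorem}[Agol \cite{Ago}, Haglund--Wise \cite{HW}]\label{agol}
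Let $Q$ act geometrically on a hyperbolic CAT(0) cube complex. Then $Q$ has a finite index subgroup that acts freely with special quotient, and every quasiconvex subgroup of $Q$ is separable.
\end{theorem}

In particular, given quasiconvex subgroups $Q_1,\dots,Q_k$ with finite index subgroups $Q_i'$, there is a normal subgroup $Q'$ of finite index in $Q$ with $Q'\cap Q_i\le Q_i'$ for all $i$. We refer to this as \emph{separability}.

\begin{proposition}\label{wreath}
For a suitable choice of levels, $H$ has a finite index subgroup $N\rtimes Q$, where $Q$ preserves $D$ and acts freely and cocompactly on it. This subgroup is isomorphic to the semidirect product of $Q$ with the graph product of the groups $\Z^{r(e)}$ over $\E_D$, on which $Q$ acts by permuting the factors.
\end{proposition}

\begin{proof}
For $e\in\E_D$, the stabilizer $N_e$ normalizes $A_e$. So it is generated by the $A_f$ with $f\in\st e\cap\E_D$ \cite{AM}, and hence lies in $H_e^*$. The image of $H_e$ in $H/N$ acts cocompactly on the convex set $Y_e\cap D$, so it is quasiconvex. By separability there is a finite index subgroup $H'\ge N$ such that $H'/N$ acts freely on $D$ and $H'_e\le H_e^*$ for every $e\in\E$.

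We can therefore choose the sets $\mathbb L_e$ and the level maps anew, $H'$-equivariantly. Define $\ell$ and $D$ using this choice. The group $H'$ acts on the set of realized points of $\prod_e\mathbb L_e$.

The subgroup $N$ acts simply transitively on this set. Indeed, by Lemma \ref{domain} any realized point has an $N$-translate that is realized at some $y\in D$, and a unique element of $A_y$ then moves it to $\ell$. An element of $N$ that fixes $\ell$ preserves $D$, so it lies in $A_y$ and is trivial.

Hence $H'=N\rtimes Q$, where $Q$ is the stabilizer of $\ell$. Since $Q_e\le H_e^*$ centralizes $A_e$, we can choose bases of the groups $A_e$ that are permuted by $Q$.
\end{proof}

The proposition remains true when $Q$ is replaced by a finite index subgroup.

\section{Chambers and types}\label{types}

\subsection{Decorations}
A \emph{frame} at a cube $c$ is an ordering of $\si(c)$. The \emph{label} of a framed vertex, or of an oriented edge, is its $\G$-orbit. Consider subcomplexes of $Y$ and their quotients by free actions. A \emph{decorated map} between two of these is a combinatorial map $\pi$, together with bijections $\si(c)\to\si(\pi c)$, that preserves labels and respects the inclusions $\si(c)\subset\si(c')$ for faces $c'\subset c$. Elements of $\G$ are decorated automorphisms of $Y$.

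The decorated complex $D$ determines the graph $\E_D$ and the function $r$. The vertices of $\E_D$ correspond to the connected sets $Y_e\cap D$. By the Helly property, two vertices are adjacent exactly when these sets meet. The label of a frame determines the ranks of its entries.

\subsection{Chambers}
Fix a part $Y_U$, and now use the word \emph{branch} for the positive half-space of one of its walls. The \emph{base} of a branch is the set of vertices outside it that are adjacent to it. Two branches are \emph{equivalent} if a decorated automorphism of $Y_U$ maps one to the other, fixing each vertex $y$ of the base and each element of $\si(y)$.

Equivalent branches have the same base and the same apexes. So they cross the same walls, and distinct ones are disjoint. Given two of them, use the automorphism on the first, its inverse on the second, and the identity elsewhere. This defines a decorated automorphism, which we call a \emph{swap}.

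If $y$ is in the base of $B$, then $aB$ is equivalent to $B$ for every $a$ in $\gen{\si(y)}$ or in $A_y$. Indeed, if $e$ is an apex of $B$ then the base lies in $Y_e$, and the other $e\in\si(y)$ preserve $B$.

Select one branch from each equivalence class, and consider the vertices that lie only in selected branches. If there are any, they span a convex subcomplex, which we call a \emph{chamber}. At each of its vertices, a chamber contains all incoming edges and exactly one outgoing edge from each class. So no chamber properly contains another. Decorated automorphisms permute the chambers. If a part is a point, we regard it as its own chamber.

\begin{lemma}\label{chamber}
There is a finite chamber $Y_0$ and a decorated retraction $\kappa:Y_U\to Y_0$ that restricts to an isomorphism on every chamber. The finite group $\aut Y_0$ of decorated automorphisms is transitive on the framed vertices of $Y_0$ with a given label.
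\end{lemma}

\begin{proof}
Fix a vertex $y_0$ and a point $g\in X(y_0)$. In each class select the branch containing $y_0$, if there is one. Failing that, select a branch $B$ with $g\in X(B)$, if there is one. Let $Y_0$ be the resulting chamber.

We show that $g\in X(y)$ for all $y\in Y_0$, so that $Y_0$ is finite by Lemma \ref{atom}(1). By Lemma \ref{atom}(3), it is enough to consider an edge $y\to y'$ of $Y_0$ with $g\in X(y)$. Let it enter $B$. Some $a\in\gen{\si(y)}$ satisfies $g\in aX(y')\subset X(aB)$, and $aB$ is equivalent to $B$. Since $B$ was selected, $g\in X(B)$. Hence $g\in X(y')$.

Finitely many classes have a base that meets $Y_0$. For each of them, define a \emph{fold} by mapping every unselected branch onto the selected one by a swap, and fixing everything else. Let $\kappa_1$ be the composition of these folds in some order. It is a decorated map that fixes $Y_0$.

If $y\notin Y_0$, then a shortest path from $Y_0$ to $y$ begins with an edge that enters an unselected branch. The fold for that class moves this edge into $Y_0$, and the other folds fix it. So $\kappa_1$ moves $y$ strictly closer to $Y_0$, and its iterates converge to a retraction $\kappa$.

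On any chamber, a fold agrees with a swap or with the identity. So $\kappa$ is injective on each chamber, and each chamber is finite. Then $\kappa$ agrees on it with a decorated automorphism. The image is a chamber inside $Y_0$, and so equals $Y_0$.

Finally, if $h\in\G$ takes one framed vertex of $Y_0$ to another, then so does the automorphism $\kappa h|_{Y_0}$.
\end{proof}

This is the point at which the action of the whole group $G$ is essential.

\subsection{Invariant types}
Let $Q$ and $D$ be as in Proposition \ref{wreath}. Suppose that $\Sigma=D\cap Y_U$ is nonempty, and let $Q_\Sigma$ be its stabilizer. At each of its vertices, $\Sigma$ contains all incoming edges of $Y_U$, because $\si$ grows when we move backwards along an edge.

Consider a class whose base contains a vertex $y\in\Sigma$. By Lemma \ref{domain}, the number $m$ of its branches that meet $\Sigma$ equals the number of $A_y$-orbits in the class. We call $m$ the \emph{multiplicity}. By Lemma \ref{count}, it depends only on $n$ and on the label of any edge entering a branch of the class.

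By separability, we may shrink $Q$ so that the stabilizer in $Q$ of each such class fixes these $m$ branches. We can then \emph{number} them by $\Z/m$, invariantly under $Q$. We also assume that $Q\backslash D$ is special.

\begin{proposition}\label{typing}
There is a decorated map $\pi:\Sigma\to Y_0$, invariant under a finite index subgroup of $Q_\Sigma$, with the following properties at each vertex $y$.
\begin{enumerate}[(1)]
\item It induces bijections from the incoming edges at $y$ to the incoming edges at $\pi y$, and from the classes of outgoing edges at $y$ to the outgoing edges at $\pi y$.
\item A set of edges at $y$ spans a cube exactly when their images are distinct and span a cube.
\end{enumerate}
\end{proposition}

\begin{proof}
For a vertex $y\in\Sigma$, let $C_y\subset\Sigma$ be the following chamber. In each class select the branch containing $y$ if there is one, and otherwise the branch numbered $0$. The assignment $y\mapsto C_y$ is $Q_\Sigma$-equivariant.

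Let $y\to y'$ be an edge in the class $t$. Then $C_y$ and $C_{y'}$ coincide outside the branches of $t$. Call a decorated isomorphism $C_y\to C_{y'}$ \emph{admissible} if it is the identity there. A \emph{flat connection} on a subcomplex of $\Sigma$ assigns an admissible isomorphism to each edge, so that all squares commute. The maps $(\kappa|_{C_{y'}})^{-1}\kappa|_{C_y}$ form a flat connection on $\Sigma$. Our task is to find an invariant one.

We need the following observation. Consider a flat connection on a square, with maps $a,a'$ on two opposite edges of class $t$, and maps $b,b'$ on the other two edges, so that $a'=b'ab^{-1}$. Then
\begin{equation}\label{transport}
\text{if $a_1$ is admissible on the edge of $a$, then $b'a_1b^{-1}$ is admissible.}
\end{equation}
To see this, write $a_1=a\theta$, where $\theta$ is the identity outside the selected branch of $t$. The map $b$ preserves this branch, since it fixes the edge that enters it from the initial vertex of the square. So $b\theta b^{-1}$ is again the identity outside the branch, and $b'a_1b^{-1}=a'\,b\theta b^{-1}$ is admissible.

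Color the walls of $\Sigma$ by their $Q_\Sigma$-orbits. By specialness, crossing walls have different colors. For a set $\omega$ of pairwise crossing walls, let $\Sigma_\omega$ be the union of the cubes that they all cross. It is a convex subcomplex of the form $[0,1]^\omega\times\Sigma'_\omega$, and its stabilizer $Q_\omega$ acts cocompactly on it. We say that data on $\Sigma_\omega$ are \emph{periodic} if they are invariant under a finite index subgroup of $Q_\omega$.

\smallskip
\emph{Claim.} Let $I$ be a set of colors not occurring in $\omega$. Suppose that admissible isomorphisms are given periodically on the edges of $\Sigma_\omega$ with colors in $I$, and that on each cube of $\Sigma_\omega$ they extend to a flat connection. Then they extend to a periodic flat connection on $\Sigma_\omega$.

\smallskip
We use descending induction on $|\omega|$. First we enlarge $I$ by a color $i$ that does not occur in $\omega$. For each wall $w$ of color $i$ that crosses $\Sigma_\omega$, the induction hypothesis gives a periodic flat connection on $\Sigma_{\omega\cup\{w\}}$ extending the given data. Keep only its values on the edges dual to $w$.

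There are finitely many orbits of such walls. By separability, these choices can be made invariantly under a finite index subgroup of $Q_\omega$. A cube is crossed by at most one wall of color $i$, so the enlarged data still extend over every cube.

After finitely many such steps, only the edges dual to $\omega$ remain. For each vertex $z$ of $\Sigma'_\omega$, let $F_z$ be the nonempty finite set of flat connections on the cube $[0,1]^\omega\times\{z\}$. By \eqref{transport}, conjugation by the maps already chosen gives a bijection $F_z\to F_{z'}$ for each edge $zz'$. These bijections commute around squares, and $\Sigma'_\omega$ is simply connected. So the set of parallel sections is finite and nonempty, and each section is periodic. Any one of them completes the connection. This proves the claim.

\smallskip
Apply the claim with $\omega=I=\emptyset$. Since $\Sigma$ is simply connected, we obtain isomorphisms $\pi_y:C_y\to Y_0$ that are compatible with the connection. They are invariant under a finite index subgroup, because $\aut Y_0$ is finite.

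Put $\pi(y)=\pi_y(y)$. A cube with terminal vertex $y^+$ lies in $C_{y^+}$, and by admissibility $\pi$ agrees on it with $\pi_{y^+}$. So $\pi$ is a decorated map. An admissible isomorphism for $y\to y'$ takes the outgoing edge of $C_y$ at $y$ in that class to the edge $y\to y'$. So on the edges at $y$, the map $\pi$ replaces each outgoing edge by its representative in $C_y$ and then applies $\pi_y$. Statements (1) and (2) follow, since equivalent branches cross the same walls.
\end{proof}

For a part that is a point, such a map $\pi$ exists once the stabilizer fixes $\si(y)$ pointwise. We fix one complex $Y_0$ for each $\G$-orbit of parts. By separability, we may shrink $Q$ so that the maps $\pi$ are defined on all parts of the finite complex $Q\backslash D$.

\section{Common covers and the proof of Theorem \ref{graphs}}\label{covers}

Let $\Ga$ be square-free, and let $G$ and $H$ act geometrically on a connected locally finite graph. Both are lattices in its automorphism group $\G$. Choose one $n$ that works for both in Lemma \ref{rot}. Apply Sections \ref{quotient} and \ref{types} to both lattices. This gives finite index subgroups $N_i\rtimes Q_i$ and finite decorated complexes $Z_i=Q_i\backslash D_i$, for $i=1,2$.

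\begin{proposition}\label{common}
The complexes $Z_1$ and $Z_2$ have a common finite decorated cover.
\end{proposition}

\begin{proof}
\emph{Step 1. The parts.} Fix a $\G$-orbit $\tau$ of parts, with its complex $Y_0$. Let $Z_i^\tau$ be the union of the corresponding parts of $Z_i$, and let $\pi_i:Z_i^\tau\to Y_0$ be the maps from Proposition \ref{typing}. They preserve labels. So all the classes that lie over a given wall $W$ of $Y_0$ have the same multiplicity $m_W$, in both $Z_1$ and $Z_2$.

For $\theta\in\aut Y_0$ we define a complex $Z(\theta)$. Its vertices are the triples $(p_1,p_2,j)$, where
\[
\theta\pi_1(p_1)=\pi_2(p_2)=:y,\qquad j\in\prod_W\Z/m_W ,
\]
and the product runs over the walls $W$ of $Y_0$ that have $y$ on their negative side.

Suppose that edges $p_1\to p_1'$ and $p_2\to p_2'$ lie over the same edge of $Y_0$, dual to $W$. If the number of the second minus the number of the first equals $j_W$, we join $(p_1,p_2,j)$ to $(p_1',p_2',j')$, where $j'$ is $j$ with the coordinate $j_W$ deleted. We add cubes over pairs of cubes in the same way. This makes sense because the numbers are constant along walls.

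Both projections $Z(\theta)\to Z_i^\tau$ are coverings. Indeed, an outgoing edge at $p_1$ has exactly one partner at $p_2$ with the right number. An incoming edge at $p_1$ determines an incoming edge at $p_2$, and the two together determine the missing coordinate of $j$. Proposition \ref{typing}(2) takes care of the cubes.

Let $Z^\tau$ be the disjoint union of all the $Z(\theta)$. Each of its vertices \emph{matches} the frames at $p_1$ with frames at $p_2$ having the same labels. By the transitivity in Lemma \ref{chamber}, the number of vertices of $Z^\tau$ that match two given framed vertices with the same label depends only on that label. Each component of $Z_1^\tau$ maps onto $Y_0$, so it follows that $Z^\tau\to Z_1^\tau$ has constant degree.

\smallskip
\emph{Step 2. The bridges.} Label a pair consisting of a framed vertex and a bridge at that vertex by its $\G$-orbit. By Lemmas \ref{domain} and \ref{count}, two matched framed vertices have the same number of bridges with each label. At every vertex of $Z^\tau$, choose a label-preserving bijection between the bridges at $p_1$ and those at $p_2$. Replace $Z^\tau$ by a disjoint union of copies of itself, one for each way of making all these choices. Then take further copies, so that all the $Z^\tau$ have the same degree $d$ over $Z_1^\tau$.

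We now have a common cover of $Z_1$ and $Z_2$ cut at the midpoints of the bridges. Each of its half-bridges matches a half-bridge $\ep_1$ of $Z_1$ with a half-bridge $\ep_2$ of $Z_2$, and identifies $\si(\ep_1)$ with $\si(\ep_2)$.

Label framed oriented bridges by their $\G$-orbits. Let $\ep_1$ and $\ep_2$ be framed half-bridges with the same label $\lambda$. Extend the frame of $\ep_1$ to a frame of its endpoint. The number of extensions for $\ep_2$ that give a pair with the same label depends only on $\lambda$. By Step 1 and the symmetry of our choices, the number of times that $\ep_1$ is matched with $\ep_2$ therefore depends only on $\lambda$. It must equal $d/\nu_\lambda$, where $\nu_\lambda$ is the number of framed oriented bridges of $Z_2$ with label $\lambda$.

Reversing orientations does not change this number. So for each pair of bridges, and each identification of their sets $\si$, the cover has equally many half-bridges over the two ends. Pair them off and glue.
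\end{proof}

\begin{proof}[Proof of Theorem \ref{graphs}]
Assume (1). A component of the cover in Proposition \ref{common} gives a decorated isomorphism $D_1\to D_2$ that conjugates a finite index subgroup $Q_1'\le Q_1$ to a finite index subgroup $Q_2'\le Q_2$. It induces an equivariant isomorphism $\E_{D_1}\to\E_{D_2}$ that preserves $r$. By Proposition \ref{wreath},
\[
N_1\rtimes Q_1'\cong N_2\rtimes Q_2'.
\]
So $G$ and $H$ are commensurable. The converse is Proposition \ref{square} below.
\end{proof}

\section{Arbitrary model geometries and the corollaries}\label{general}

\begin{proof}[Proof of sufficiency in Theorem \ref{main}]
Let $G$ satisfy (1) and (2), and let $H$ share a model geometry with $G$. Both groups are lattices in its isometry group $\G$. If $G$ is abelian, then $H$ is virtually abelian of the same rank, because it is quasi-isometric to $G$ \cite{Gro}. So assume that $G$ is not abelian.

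Let $\K$ be the commensurated open subgroup from Lemma \ref{center}. Since $\G$ is compactly generated, $\G/\K$ is the vertex set of a connected locally finite $\G$-graph $\Xi$. If the center of $G$ is trivial, then $\K$ is compact, and Theorem \ref{graphs} applies to $\Xi$.

Otherwise $G=\gen v\times G(L)$ and $\K\approx\gen v$. Pass to subgroups of index at most two in $\G$ and $H$, so that they preserve the two ends of $\gen v$. Formula \eqref{transfer}, with $\rho=1$ and a relatively compact Borel fundamental domain, defines a homomorphism $\phi:\G\to\R$ that is bounded on compact sets. For $x$ in the fundamental domain, $xv^j$ moves along $\gen v$ in the positive direction at a uniform linear rate. So $\phi(v)>0$.

The group $H\cap\K$ is two-ended. Let $z$ be an element of infinite order in it. Then $\phi(z)\ne0$, because $\gen z\approx\gen v$. Each $h\in H$ satisfies a relation $hz^ah^{-1}=z^b$ with $a,b\ne0$, and applying $\phi$ gives $a=b$. Since $H$ is finitely generated, we may replace $z$ by a power that is central. Since $\phi(H)$ is free abelian of finite rank, $H$ has a finite index subgroup $\gen z\times H_1$.

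Both $v$ and $z$ have finite orbits on $\Xi$. It follows that $G(L)$ and $H_1$ act geometrically on $\Xi$. By Theorem \ref{graphs} they are commensurable, and hence so are $G$ and $H$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{leighton}]
Apply Theorem \ref{graphs} to the $1$-skeleton of the common universal cover.
\end{proof}

\begin{proof}[Proof of Corollary \ref{trees}]
The RAAGs defined by trees of diameter $4$ are pairwise quasi-isometric \cite{BN}, and they fall into infinitely many commensurability classes \cite{CKZ}. They are one-ended, and they are action rigid by Theorem \ref{main}.
\end{proof}

\section{Flexibility}\label{flex}

The next two propositions complete the proofs of Theorems \ref{main} and \ref{graphs}.

\begin{proposition}[{Huang \cite[Theorem 1.8]{Hua18}}]\label{square}
If $\Ga$ has an induced square, then some group that is not residually finite acts geometrically on $X(\Ga)$ by automorphisms.
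\end{proposition}

Such a group is not commensurable with $G(\Ga)$, since RAAGs are residually finite. The second construction is a variant of those in \cite{LM,Hug1,Hug2}. We include it because we need the whole group $G(\Ga)$ to act on the model.

\begin{proposition}
If $G(\Ga)$ is not abelian and its center has rank at least two, then it is not action rigid.
\end{proposition}

\begin{proof}
Write $G(\Ga)=\Z^2\times G(\Ga')$, and choose nonadjacent vertices $x,y\in\Ga'$. Let $\alpha=(1+\sqrt{-7})/2$ and $\mathcal O=\Z[\alpha]\subset\C$. The subgroups $\alpha\mathcal O$ and $\bar\alpha\mathcal O$ have index two. The number $\zeta=\bar\alpha/\alpha$ has modulus one and is not a root of unity.

Consider a graph of groups with two vertices, each with group $\mathcal O$. Join them by two edges labeled $y$, which identify the two groups, and by one edge labeled $x$, which identifies $\alpha\mathcal O$ with $\bar\alpha\mathcal O$. The fundamental group is
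\[
J=\gen{\,\mathcal O,s,t\mid [s,\mathcal O]=1,\ \ t\lambda t^{-1}=\zeta\lambda\text{ for }\lambda\in\alpha\mathcal O\,}.
\]
Each vertex of the Bass--Serre tree lies on two edges with each label. So we may identify this tree with the Cayley graph of the free group $F=G(\{x,y\})$, and $J$ permutes the cosets of $\gen x$ and those of $\gen y$. The group $J$ also acts on $\C$: the subgroup $\mathcal O$ translates, $s$ acts trivially, and $t$ multiplies by $\zeta$. The diagonal action on the product of $\C$ and the tree is geometric.

Let $\Delta$ be the graph whose vertices are the pairs $(w,S)$, where $w\in\Ga'\sm\{x,y\}$ and $S\subset F$ is a coset of $G(\lk w\cap\{x,y\})$. Two pairs are adjacent if their first entries are adjacent and their cosets meet. Comparing presentations shows that $G(\Ga')=G(\Delta)\rtimes F$. In its Cayley graph, a vertex $(k,p)$ is joined to $(k,p')$ when $p$ and $p'$ are adjacent in $F$, and to $(k\,(w,S)^{\pm1},p)$ when $p\in S$.

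The group $J$ acts on $\Delta$. So $H=G(\Delta)\rtimes J$ acts on this Cayley graph, with the same vertex stabilizers as $J$ has on the tree, and with two orbits of vertices. It acts on $\C$ through $J$. Hence both $H$ and $G(\Ga)$ act geometrically on the product of $\C$ and the Cayley graph of $G(\Ga')$.

Every finite index subgroup of $H$ contains some $t^j$ with $j>0$, and some $\lambda\in\mathcal O$ with $t^j\lambda t^{-j}=\zeta^j\lambda\ne\lambda$. These two elements generate a group that is neither abelian nor free. By \cite{Bau}, no finite index subgroup of $H$ embeds in a RAAG.
\end{proof}

\end{document}
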